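\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\vs}{\varsigma}
\newcommand{\ve}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The sharp angular regularity under the null condition]{The sharp angular regularity for global solutions to quasilinear wave systems in 3D under the null condition}
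\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove small data global existence for quadratic quasilinear wave systems in three space dimensions under the null condition, in unweighted Sobolev spaces with $\sigma$ angular derivatives, for every $\sigma>\frac12$. At the regularity of the classical local theory, $\frac74$ angular derivatives suffice. This improves a theorem of Zhang and Zhou, which requires more than two. For systems the exponent $\frac12$ is optimal. Below it there is finite time blow-up from arbitrarily small data, however smooth, and at $\sigma=\frac12$ the uniform bounds fail. The same threshold holds for spatial weights $\la x\ra^\sigma$.
\end{abstract}

\maketitle

\section{Introduction}

Klainerman \cite{Kl} and Christodoulou \cite{Ch} showed that in three space dimensions the null condition prevents singularities from forming out of small, smooth and localized data. Much later work asks how much localization is needed. Pusateri and Shatah \cite{PS} use the weight $|x|^2$, and Hidano and Yokoyama \cite{HY} use the weight $\la x\ra$ for radial data. Gao and Yin \cite{GY} recently reached $\la x\ra^{1+}$ for the potential flow of a Chaplygin gas. For cubic nonlinearities any positive power of $\la x\ra$ is enough \cite{GLY}.

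Angular regularity is a weaker substitute for spatial weights, and it has long been used for semilinear equations \cite{MNNO,St,Ho}. For the scalar quasilinear equation with null condition, Zhang and Zhou \cite{ZZ} proved global existence with no weight at all, for data with
\begin{equation}\label{ZZ}
\begin{gathered}
\|\pa u[0]\|_{H^{\frac52+3\delta}}\le M,\qquad \|\Lambda_\omega^{2+\delta}\pa u[0]\|_{H^{\frac12+\delta}}\le N,\\
(MN)^{1+\frac\delta2}+M^{1-\frac\delta4}N^{1+\frac{5\delta}4}\ll1 .
\end{gathered}
\end{equation}
Here $\Lambda_\omega=(1-\Delta_{\Sp})^{1/2}$ and $\pa u[0]=(\nabla u_0,u_1)$. We ask how far the number of angular derivatives can be lowered, and whether they can be dispensed with.

We study systems for $u:[0,\infty)\times\R^3\to\R^m$ of the form
\begin{equation}\label{eq}
\Box u=\cH(u,u)+\cQ(u,u),\qquad (u,\pa_tu)|_{t=0}=(u_0,u_1),
\end{equation}
where $\Box=\pa_t^2-\Delta$ and
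\[
\cH(f,g)^I=h^{i\alpha\beta}_{IJK}\,\pa_i\pa_\alpha f^J\,\pa_\beta g^K,\qquad
\cQ(f,g)^I=q^{\alpha\beta}_{IJK}\,\pa_\alpha f^J\,\pa_\beta g^K .
\]
Lowercase Latin indices are spatial and Greek indices run from $0$ to $3$. The coefficients are real constants satisfying the symmetry and null conditions
\[
h^{i\alpha\beta}_{IJK}=h^{i\alpha\beta}_{JIK},\qquad
h^{i\alpha\beta}_{IJK}\xi_i\xi_\alpha\xi_\beta=q^{\alpha\beta}_{IJK}\xi_\alpha\xi_\beta=0\quad\text{for all null }\xi .
\]
The equation of \cite{ZZ} is the case $m=1$, $q=0$. The classical local theory \cite{Ka} applies when $\pa u[0]\in H^s$ with $s>\frac52$ and $\pa u[0]$ is small in $L^\infty$. The solution then continues as long as $\pa u$ stays small in $L^\infty$ and bounded in $W^{1,\infty}$.

\begin{theorem}\label{main}
Let $\frac12<\sigma\le\frac74$, $\delta>0$ and $0<s_0<\frac12$. Put
\[
s=2+\frac5{8\sigma-4}+2\delta,\qquad s_1=\frac34+\delta,
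\]
\[
\|f\|_X=\||D|^{s_0}f\|_{H^{s-s_0}}+\||D|^{s_0}\Lambda_\omega^\sigma f\|_{H^{s_1-s_0}}\le\|f\|_{H^s}+\|\Lambda_\omega^\sigma f\|_{H^{s_1}} .
\]
There is $\ve>0$ such that, if $\pa u[0]\in H^s$ and $\|\pa u[0]\|_X\le\ve$, then \eqref{eq} has a unique global solution with $\pa u\in C([0,\infty);H^s)$, and
\begin{equation}\label{unif}
\sup_{t\ge0}\|\pa u(t)\|_X\lesssim\|\pa u[0]\|_X .
\end{equation}
The solution scatters in the energy norm. Any two such solutions satisfy
\begin{equation}\label{lip}
\sup_{t\ge0}\|\pa u(t)-\pa\tilde u(t)\|_{L^2}\lesssim\|\pa u[0]-\pa\tilde u[0]\|_{L^2}.
\end{equation}
\end{theorem}

By interpolation between $\sigma=0$ and $\sigma=2$,
\begin{equation}\label{weight}
\|\Lambda_\omega^\sigma f\|_{H^{s-\sigma}}\lesssim\|\la x\ra^\sigma f\|_{H^s}.
\end{equation}
Since $s_1\le s-\sigma$, Theorem \ref{main} also gives global existence, with $\pa u$ uniformly small in $H^s$, when $\la x\ra^\sigma\pa u[0]$ is small in $H^s$. The next two theorems show that the range $\sigma>\frac12$ cannot be enlarged, even under this stronger weighted hypothesis.

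\begin{theorem}\label{blowup}
There is a system \eqref{eq} with the following property. Let $0\le\sigma<\frac12$, $s\ge0$ and $p>\frac2{1-2\sigma}$. For every sufficiently small $\ve>0$ there are Schwartz data with $\|\la x\ra^\sigma\pa u[0]\|_{H^s}\le\ve$ for which no smooth solution exists on $[0,\ve^{-p}]\times\R^3$.
\end{theorem}

In particular, the null condition does not imply small data global existence in any space $H^s$.

\begin{theorem}\label{endpoint}
There is a system \eqref{eq}, with $q=0$, such that for all $s\ge1$, $\ve>0$ and $C_0>0$ some global smooth solution satisfies
\[
\|\la x\ra^{\frac12}\pa u[0]\|_{H^s}\le\ve,\qquad \sup_{t\ge0}\|\pa u(t)\|_{H^s}\ge C_0 .
\]
\end{theorem}

\begin{remark}
For $\sigma=\frac74$ we have $s=\frac52+2\delta$, and Theorem \ref{main} covers all data satisfying \eqref{ZZ}, including those with $M$ or $N$ large. Let $\eta=\delta/4$, with $\delta$ as in \eqref{ZZ}. Use Theorem \ref{main} with $\sigma=\frac74$, $s=\frac52+\eta$ and $s_0=\frac12-\eta$. By H\"older's inequality,
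\[
\|f\|_X\lesssim\|f\|_{\dot H^{\frac52+\eta}}+\|\Lambda_\omega^2f\|_{\dot H^{\frac12-\eta}}+\|\Lambda_\omega^2f\|_{\dot H^{\frac12+\eta}}.
\]
When $q=0$ we may replace $u$ by $\ell u(t/\ell,x/\ell)$. The new data have $X$ norm $\lesssim M\ell^{-1-\eta}+N\ell^{1+\eta}+N\ell^{1-\eta}$. Choose $\ell$ to make the first term a small constant. The other two are then small, because $MN$ and
\[
M^{1-\eta}N^{1+\eta}=(MN)^{\frac{2(1-\eta)}3}(M^{1-\eta}N^{1+5\eta})^{\frac13}
\]
are small. The bounds \eqref{unif} and \eqref{lip} are in different norms from those stated in \cite{ZZ}.
\end{remark}

\begin{remark}
Some questions remain open. Our counterexamples have a non-diagonal principal part, and we do not know whether $\frac12$ is the threshold for a single equation. At $\sigma=\frac12$ we disprove the uniform bound but do not decide global existence. The exponent $s$ in Theorem \ref{main} tends to infinity as $\sigma\downarrow\frac12$, and we do not claim that it is optimal.
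\end{remark}

The main new estimate bounds a null form in $L^1_tL^2_x$ at the cost of $\frac12+$ angular derivatives on one factor and none on the other. We write the first factor as a superposition of plane waves, and control the second by its energy flux through null hyperplanes. This way of proving the Klainerman--Machedon estimates \cite{KM} goes back to Tataru \cite{Ta} and Klainerman and Rodnianski \cite{KR}. Our gain comes from two observations. First, a wave of unit frequency and angular frequency $\nu$ is made, at distance $R$ from the origin, of plane waves within an angle of about $\max(\nu/R,R^{-1/2})$ of the radial direction. Second, the error made by using flat hyperplanes for the quasilinear equation is itself a null form, up to a term controlled by local energy decay.

We measure the flux with a ghost weight in the sense of Alinhac \cite{Al}, built from the first factor. Building the weight from a second solution is also the mechanism of the div-curl lemma used in \cite{ZZ} and of the identities of Planchon and Vega \cite{PV}. From \cite{ZZ} we take the general scheme of combining an angular Littlewood--Paley decomposition with translated local energy estimates, but no result of that paper is used.

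Section 2 collects notation and algebraic facts. Section 3 contains the local energy and flux estimates, and Section 4 the null form estimate. The bootstrap argument is set up in Section 5 and closed in Section 6. Section 7 proves Theorems \ref{blowup} and \ref{endpoint}.

\section{Preliminaries}

\subsection{Notation and conventions}
We write $\pa=(\pa_t,\nabla)$ and $L^pL^q=L^p([0,T];L^q(\R^3))$. The number $\eta>0$ is small in terms of $\sigma,\delta,s_0$. In Sections 2--6 implicit constants may depend on these parameters and on the system, but never on $T$. Until the end of Section 6, all functions are smooth and are Schwartz in $x$.

Spatial frequencies $\lambda,\mu$ range over $2^{\mathbb Z}$, and $\lambda_+=\max(\lambda,1)$. Angular frequencies $\nu$ range over $\{1,2,4,\dots\}$. For a rigid motion $\Gamma$ of $\R^3$ we put $v^\Gamma(t,x)=v(t,\Gamma x)$.

\subsection{Frequency decomposition}
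Let $P_\lambda$ be radial homogeneous Littlewood--Paley projections, and let $\Pi_n$ project onto spherical harmonics of degree $n$. Fix an even $\psi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and set
\[
R_{\le\nu}=\sum_{n\ge0}\psi\Big(\frac{n+1/2}\nu\Big)\Pi_n,\qquad R_1=R_{\le1},\qquad R_\nu=R_{\le\nu}-R_{\le\nu/2}\quad(\nu\ge2).
\]
We say that $f$ has \emph{degree} $\le n$ if $\Pi_jf=0$ for $j>n$. The Fourier transform commutes with $\Pi_j$, a derivative $\pa_i$ shifts degrees by at most one, and the degree of a product is at most the sum of the degrees. If $f$ has degree $\lesssim\nu$, then $\|f\|_{L^\infty(\Sp)}\lesssim\nu\|f\|_{L^2(\Sp)}$. If $f$ also has frequency $\sim\mu$, Bernstein's inequality and the trace bound $|x|^2\|f(|x|\,\cdot)\|_{L^2(\Sp)}^2\le2\|f\|_{L^2}\|\nabla f\|_{L^2}$ give
\begin{equation}\label{point}
|f(x)|\lesssim\min\{\mu^{\frac32},\,\mu^{\frac12}\nu|x|^{-1}\}\|f\|_{L^2}.
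\end{equation}

\begin{lemma}\label{avg}
\begin{enumerate}
\item We have $R_{\le\nu}f=\int_{SO(3)}K_\nu(O)f^O\,dO$, where
\[
\int(1+\nu|O-I|)\,|K_\nu(O)|\,dO\lesssim1 .
\]
The operator $R_\nu$ has a representation of the same kind.
\item If $f$ has degree $\lesssim\nu$, then $f^O-f$ is the integral of rotations of $f$ against a measure of mass $\lesssim\nu|O-I|$.
\item If $f$ has frequency $\sim\lambda$, then $\pa_if$ is the integral of translates of $f$ against a measure of mass $\lesssim\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\vartheta\in[0,\pi]$ be the angle of $O$. The characters of $SO(3)$ are $\sin((n+\frac12)\vartheta)/\sin\frac\vartheta2$. Hence (1) holds with
\[
\sin\tfrac\vartheta2\,K_\nu(O)=\sum_{n\in\mathbb Z}\psi\Big(\frac{n+1/2}\nu\Big)(n+\tfrac12)\sin\big((n+\tfrac12)\vartheta\big).
\]
By Poisson summation the right side is $O(\nu^2(1+\nu\vartheta)^{-10})$. Haar measure has density $\frac2\pi\sin^2\frac\vartheta2$ in $\vartheta$, and the bound follows. For (2), the rotations of $f$ about a fixed axis form a trigonometric polynomial of degree $\lesssim\nu$ in the angle. Its derivative is its convolution with a kernel of mass $\lesssim\nu$. Part (3) is standard.
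\end{proof}

\subsection{Algebra of null forms}
For $a,b\in\R^{1+3}$ let $Q_0(a,b)=a_0b_0-\sum a_ib_i$ and $Q_{\alpha\beta}(a,b)=a_\alpha b_\beta-a_\beta b_\alpha$. For functions, $Q(f,g)$ means $Q(\pa f,\pa g)$. Put
\[
G(a,b)=\Big(Q_0(a,b)^2+\sum_{\alpha<\beta}Q_{\alpha\beta}(a,b)^2\Big)^{\frac12},\qquad G[f,g]=\sum_{J,K}G(\pa f^J,\pa g^K),
\]
and $G[\nabla f,g]=\sum_iG[\pa_if,g]$. For a unit vector $n\in\R^3$ let $\xi_n=(1,n)$ and $\bar\pa_nv=\nabla v-n\,\pa_tv$. Since $\pa v=\xi_n\pa_tv+(0,\bar\pa_nv)$ and $G(\xi_n,\xi_n)=0$,
\begin{equation}\label{good}
G(\xi_n,\pa v)\lesssim|\bar\pa_nv|.
\end{equation}

\begin{lemma}\label{alg}
Let $Z(a,b,c)=Z^{\alpha\beta\gamma}a_\alpha b_\beta c_\gamma$ satisfy $Z(\xi,\xi,\xi)=0$ for null $\xi$. Then
\begin{gather}
|Z(a,b,c)|\lesssim G(a,b)|c|+G(a,c)|b|,\label{Z1}\\
|Z^{\alpha\beta\gamma}\pa_\alpha\pa_\beta f\,\pa_\gamma g|+G[\pa_tf,g]\lesssim G[\nabla f,g]+|\Box f||\pa g|.\label{Z2}
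\end{gather}
Moreover $|\cH(f,g)|\lesssim|h|\,G[\nabla f,g]$ and $|\cQ(f,g)|\lesssim G[f,g]$.
\end{lemma}

\begin{proof}
The cubic $Z(\xi,\xi,\xi)$ equals $Q_0(\xi,\xi)\ell(\xi)$ with $\ell$ linear. The form $Z-Q_0(a,b)\ell(c)$ has zero symmetrization, so it is a combination of differences of monomials related by a transposition. Thus $Z$ is a combination of terms $Q(a,b)c_\gamma$, $Q(a,c)b_\gamma$ and $Q(b,c)a_\gamma$.

For the last type write $b=\kappa a+b'$, with $b'$ orthogonal to $a$ in the Euclidean sense. Then $|\kappa||a|\le|b|$ and $|a||b'|\le G(a,b)$. Hence $|a|G(b,c)\lesssim|b|G(a,c)+G(a,b)|c|$, which proves \eqref{Z1}.

The same decomposition writes $Z^{\alpha\beta\gamma}\pa_\alpha\pa_\beta f\pa_\gamma g$ as a combination of $Q(\pa_\alpha f,g)$ and $\Box f\,\pa_\gamma g$. The identities
\begin{align*}
Q_{ij}(\pa_tf,g)&=Q_{0j}(\pa_if,g)-Q_{0i}(\pa_jf,g),\\
Q_0(\pa_tf,g)&=\Box f\,\pa_tg-\textstyle\sum_iQ_{0i}(\pa_if,g),\\
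Q_{0j}(\pa_tf,g)&=\Box f\,\pa_jg+\textstyle\sum_iQ_{ij}(\pa_if,g)-Q_0(\pa_jf,g)
\end{align*}
remove $\alpha=0$ and give \eqref{Z2}. In $\cH$ there is no $\pa_t^2f$, so the terms with $\Box f$ cancel. The bound for $\cQ$ follows from the bilinear version of the first step.
\end{proof}

\subsection{Local energy norms}
Given $y\in\R^3$ and $R\ge1$, put
\[
e(v;t)=\big\|\la(x-y)/R\ra^{-1}\pa v(t)\big\|_{L^2}^2,\qquad e_I(v)=\sup_{t\in I}e(v;t),
\]
where $I$ runs over the nonempty intervals $[jR,(j+1)R]\cap[0,T]$, $j\ge0$. Define
\begin{gather*}
\|v\|_{LE}^2=\sup_{y,\,R\ge1}\frac1R\int_\R\ \sup_{t\in[0,T],\,|t-t'|\le R}e(v;t)\,dt'\sim\sup_{y,\,R\ge1}\sum_Ie_I(v),\\
\|v\|_{W_\mu}=\|v\|_{LE}+\mu_+^{-1}\|\Box v\|_{L^1L^2}.
\end{gather*}
These norms are invariant under rigid motions and continuous in $T$. The $LE$ norm controls $\|\pa v\|_{L^\infty L^2}$ and $R^{-1/2}\|\la(x-y)/R\ra^{-1}\pa v\|_{L^2L^2}$. By dyadic summation it also controls $\|\la x\ra^{-\frac12-\eta}\pa v\|_{L^2L^2}$.

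\section{Balance laws and local energy estimates}

In this section and the next, $u$ is a fixed function with
\begin{equation}\label{H}
\|\la x\ra^{\frac12+\eta}\pa u\|_{L^\infty L^\infty}+\|\Box u\|_{L^1L^\infty}\le\ve_1,
\end{equation}
where $\ve_1$ is a small constant.

\subsection{Balance laws}
Write
\[
\Box_uv:=\Box v-\cH(v,u)=g^{\alpha\beta}\pa_\alpha\pa_\beta v,\qquad g^{\alpha\beta}=\mathbf m^{\alpha\beta}-a^{\alpha\beta},
\]
with $\mathbf m=\operatorname{diag}(1,-1,-1,-1)$. The $a^{\alpha\beta}=a^{\beta\alpha}$ are symmetric matrices, linear in $\pa u$. Put
\begin{align*}
\cE(v)&=\|\pa v(0)\|_{L^2}+\|\Box_uv\|_{L^1L^2},\\
\cE_*(v)&=\cE(v)+\|G[u,v]+G[\nabla u,v]\|_{L^1L^2},\\
S_v&=|\Box_uv|+G[u,v]+G[\nabla u,v]+|\Box u||\pa v|.
\end{align*}
The tensor
\[
\bT^\alpha_\gamma=g^{\alpha\beta}\pa_\beta v\cdot\pa_\gamma v-\tfrac12\delta^\alpha_\gamma\,g^{\beta\beta'}\pa_\beta v\cdot\pa_{\beta'}v
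\]
satisfies $\bT^0_0\sim|\pa v|^2$ and
\begin{equation}\label{div}
\pa_\alpha\bT^\alpha_\gamma=\big(\Box_uv-(\pa_\alpha a^{\alpha\beta})\pa_\beta v\big)\cdot\pa_\gamma v+\tfrac12(\pa_\gamma a^{\alpha\beta})\pa_\alpha v\cdot\pa_\beta v .
\end{equation}
By Lemma \ref{alg},
\begin{equation}\label{div2}
|(\pa_\alpha a^{\alpha\beta})\pa_\beta v|\lesssim S_v,\qquad|\pa_\alpha\bT^\alpha_\gamma|\lesssim S_v|\pa v|.
\end{equation}

For $\xi=\xi_n$ the energy flux is
\[
\xi_\alpha\bT^\alpha_0=\tfrac12|\bar\pa_nv|^2-a^{\alpha\beta}\xi_\alpha\pa_\beta v\cdot\pa_tv+\tfrac12a^{\alpha\beta}\pa_\alpha v\cdot\pa_\beta v .
\]
By \eqref{Z1} and \eqref{good}, we have $|a^{\alpha\beta}\xi_\alpha\pa_\beta v|\lesssim|\bar\pa_nv||\pa u|+G[u,v]$, and the last term is $O(G[u,v]|\pa v|)$. Therefore
\begin{equation}\label{flux}
\xi_\alpha\bT^\alpha_0\ge\tfrac14|\bar\pa_nv|^2-C\big(S_v|\pa v|+|\pa u|^2|\pa v|^2\big).
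\end{equation}

\subsection{Local energy estimates}
The next proof uses the multiplier of \cite[Appendix]{St} and \cite{MS}, centered at an arbitrary point as in \cite{ZZ}.

\begin{proposition}\label{LE}
We have $\|v\|_{LE}+\|S_v\|_{L^1L^2}\lesssim\cE_*(v)$.
\end{proposition}

\begin{proof}
Integrating $\pa_\alpha\bT^\alpha_0$ gives
\[
\|\pa v\|_{L^\infty L^2}^2\lesssim\|\pa v(0)\|_{L^2}^2+\|S_v\|_{L^1L^2}\|\pa v\|_{L^\infty L^2}.
\]
Also $\|S_v\|_{L^1L^2}\le\cE_*(v)+\ve_1\|\pa v\|_{L^\infty L^2}$. So both $\|\pa v\|_{L^\infty L^2}$ and $\|S_v\|_{L^1L^2}$ are $\lesssim\cE_*(v)$.

Fix $y$ and $R\ge1$. Let $r=|x-y|$, $\phi=(r+R)^{-1}$ and
\[
J^\alpha=\phi\,(x-y)^j\bT^\alpha_j+\phi\,g^{\alpha\beta}\pa_\beta v\cdot v-\tfrac12\mathbf m^{\alpha\beta}\pa_\beta\phi\,|v|^2 .
\]
A computation using \eqref{div2} gives
\begin{gather*}
-\pa_\alpha J^\alpha=\frac{R(|\pa_tv|^2+|\pa_rv|^2)+(2r+R)(|\nabla v|^2-|\pa_rv|^2)}{2(r+R)^2}+\frac{R|v|^2}{r(r+R)^3}+\mathrm{Err},\\
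|\mathrm{Err}|\lesssim S_v\Big(|\pa v|+\frac{|v|}r\Big)+|\pa u|\Big(\frac{|\pa v|^2}{r+R}+\frac{|v|^2}{(r+R)^3}\Big).
\end{gather*}
By Hardy's inequality, the boundary terms and the first error contribute $O(\cE_*(v)^2)$.

Let $\mathcal L<\infty$ be the supremum over $y$ and $R\ge1$ of $\iint_{|x-y|\le R}(R^{-1}|\pa v|^2+R^{-3}|v|^2)$. We have
\[
\la x\ra^{-\frac12}\la r\ra^{-j}\le\la x\ra^{-j-\frac12}+\la r\ra^{-j-\frac12}\qquad(j=1,3).
\]
So by \eqref{H} and dyadic summation the second error contributes $O(\ve_1\mathcal L)$. Hence $\mathcal L\lesssim\cE_*(v)^2+\ve_1\mathcal L$, and the last term is absorbed. The same identity now gives $R^{-1}\int_0^Te(v;t)\,dt\lesssim\cE_*(v)^2$.

Finally, $E(t)=\int\la r/R\ra^{-2}\bT^0_0\,dx\sim e(v;t)$ satisfies $|E'|\lesssim R^{-1}E+\int S_v|\pa v|\,dx$. On each interval $I$ of length $R$ we have $\sup_IE\le R^{-1}\int_IE+\int_I|E'|$. The last, shorter interval is controlled by the energy. Summing over $I$ completes the proof.
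\end{proof}

\subsection{Flux estimates}
For a smooth function $\rho(t,\omega,p)\ge0$ on $I\times\Sp\times\R$, compactly supported in $p$, put
\[
[\rho]_I=\sup_{t\in I}\int_{\Sp}\big(\|\rho\|_{L^1_p}+\|\rho\|_{L^\infty_p}\big)\,d\omega+\|(\pa_t-\pa_p)\rho\|_{L^1(I\times\Sp\times\R)}.
\]

\begin{lemma}\label{ghost}
Fix $v$, $y$ and $R\ge1$. There are numbers $\tilde e_I\ge e_I(v)$ with $\sum_I\tilde e_I\lesssim\cE_*(v)^2$ and the following property. For every $\rho$ as above and every measurable family of Lipschitz functions $\varphi_\omega(x)$ with $|\nabla\varphi_\omega|=1$ almost everywhere,
\[
\int_I\int_{|x-y|\le R}\int_{\Sp}\rho(t,\omega,\varphi_\omega(x))\,|\bar\pa_{\nabla\varphi_\omega}v|^2\,d\omega\,dx\,dt\lesssim[\rho]_I\,\tilde e_I .
\]
The same statement holds for $v^\Gamma$ in place of $v$, still with $\sum_I\tilde e_I\lesssim\cE_*(v)^2$.
\end{lemma}

\begin{proof}
Set
\[
\tilde e_I=e_I(v)+\int_I\int\big(S_v|\pa v|+|\pa u|^2|\pa v|^2\big)\,dx\,dt .
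\]
These numbers are summable as claimed, by Proposition \ref{LE} and \eqref{H}. Let $\chi=\la(x-y)/R\ra^{-2}$ and $b(t,x)=\int_{\Sp}\int_{-\infty}^{\varphi_\omega(x)}\rho\,dp\,d\omega$. Then
\[
\pa b=\int_{\Sp}\rho(t,\omega,\varphi_\omega)\,\xi_{\nabla\varphi_\omega}\,d\omega+(b_1,0),\qquad b_1=\int_{\Sp}\int_{-\infty}^{\varphi_\omega}(\pa_t-\pa_p)\rho\,dp\,d\omega .
\]
The quantities $\sup|b|$, $\int_I\|b_1\|_{L^\infty_x}dt$ and $\sup_{t,x}\int\rho(t,\omega,\varphi_\omega)\,d\omega$ are at most $[\rho]_I$. Integrate $\pa_\alpha(\chi b\,\bT^\alpha_0)$ over $I\times\R^3$, and use \eqref{div2}, \eqref{flux}, $|\nabla\chi|\lesssim\chi/R$ and $|I|\le R$. This gives the estimate. For $v^\Gamma$, replace $y$ by $\Gamma y$ and $\varphi_\omega$ by $\varphi_\omega\circ\Gamma^{-1}$.
\end{proof}

\section{Plane waves and null form estimates}

Throughout this section $w$ has frequency $\sim\mu$ and degree $\lesssim\nu$, where $\nu\ge\mu_+$. We may take $w$ scalar.

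\subsection{Plane wave decomposition}
Let $\mathcal Rw(t,\omega,p)=\int_{x\cdot\omega=p}w$ be the Radon transform, and put
\[
f=-\frac1{8\pi^2}\,\pa_p^2(\pa_t+\pa_p)\mathcal Rw .
\]
By the Fourier slice theorem, $f$ has frequency $\sim\mu$ in $p$ and degree $\lesssim\nu$ in $\omega$.

\begin{lemma}\label{radon}
For $R\ge\nu/\mu$ and $j\in\mathbb Z$, with norms of $f$ taken on $\Sp\times\R$,
\begin{gather}
\pa w(t,x)=\int_{\Sp}\xi_\omega\,f(t,\omega,x\cdot\omega)\,d\omega,\label{r1}\\
\|(\pa_t-\pa_p)f(t)\|_{L^2}\lesssim\mu\|\Box w(t)\|_{L^2},\label{r2}\\
\|\la p/R\ra^{-1}\pa_p^jf(t)\|_{L^2}\lesssim_j\mu^{1+j}\|\la x/R\ra^{-1}\pa w(t)\|_{L^2}.\label{r3}
\end{gather}
\end{lemma}

\begin{proof}
Differentiate the inversion formula $w=-\frac1{8\pi^2}\int\pa_p^2\mathcal Rw(t,\omega,x\cdot\omega)\,d\omega$. The two extra terms in \eqref{r1} are odd in $\omega$, so they integrate to zero. Next, $(\pa_t-\pa_p)f=-\frac1{8\pi^2}\pa_p^2\mathcal R\Box w$, and Plancherel's theorem gives \eqref{r2}.

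Since $\pa_p\mathcal Rw=\omega\cdot\mathcal R\nabla w$, it suffices for \eqref{r3} to estimate $\pa_p^{2+j}\mathcal Rg$ with $g$ a component of $\pa w$. Its pairing with a test function $\theta(\omega,p)$ equals $\int g\Theta\,dx$. Here $\hat\Theta(\varrho\omega)$, for $\varrho>0$, is a combination of the two functions
\[
\varrho^j\chi(\varrho/\mu)\,(R_{\le C\nu}\hat\theta)(\pm\omega,\pm\varrho),
\]
where $\chi\in C_c^\infty(0,\infty)$ and $\hat\theta$ is the Fourier transform in $p$. Computing $\nabla\hat\Theta$ in polar coordinates gives
\[
\|\Theta\|_{L^2}\lesssim\mu^{1+j}\|\theta\|_{L^2},\qquad\||x|\Theta\|_{L^2}\lesssim\mu^{1+j}\Big(\|p\theta\|_{L^2}+\frac\nu\mu\|\theta\|_{L^2}\Big).
\]
Thus $\|\la x/R\ra\Theta\|_{L^2}\lesssim\mu^{1+j}\|\la p/R\ra\theta\|_{L^2}$, and \eqref{r3} follows by duality.
\end{proof}

\subsection{Null form estimates}
Put
\[
\beta(\mu,\nu)=\mu^{\frac12}\mu_+^{\frac12}\nu^{\frac12+\eta}.
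\]

\begin{proposition}\label{null}
For every $v$, every rigid motion $\Gamma$ and every $R>0$,
\begin{align}
\|G[w,v^\Gamma]\|_{L^1L^2}&\lesssim\beta(\mu,\nu)\,\|w\|_{W_\mu}\cE_*(v),\label{n1}\\
\|\mathbf 1_{|x|\ge R}\,G[w,v^\Gamma]\|_{L^1L^2}&\lesssim\nu\mu_+^{\frac12}(\mu R)^\eta R^{-\frac12}\,\|w\|_{W_\mu}\cE_*(v).\label{n2}
\end{align}
\end{proposition}

\begin{proof}
We write $v$ for $v^\Gamma$, and use Lemma \ref{ghost} with $y=0$. Let $R=2^j\nu/\mu\ge1$ with $j\ge0$, and let $L=\mu R$. Let $A_R$ be the ball $\{|x|\le R\}$ if $j=0$, and the annulus $\{R/2<|x|\le R\}$ otherwise. Put
\[
d_I=\mu^2\big(\mu_+e_I(w)+\mu_+^{-1}\|\Box w\|_{L^1(I;L^2)}^2\big),\qquad\text{so that}\qquad\sum_Id_I\lesssim\mu^2\mu_+\|w\|_{W_\mu}^2 .
\]
We claim that
\begin{equation}\label{box}
\int_I\int_{A_R}G[w,v]^2\,dx\,dt\lesssim\nu^2L^{2\eta-2}\,d_I\,\tilde e_I .
\end{equation}
Granting this, Cauchy--Schwarz in $t\in I$ and then in $I$ bounds the $L^1L^2$ norm over $A_R$ by the right side of \eqref{n2}. Summing over $j$ gives \eqref{n1}, and also \eqref{n2} for $R\ge\nu/\mu$. For smaller $R$, \eqref{n2} follows from \eqref{n1}.

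\emph{Step 1: the flux through hyperplanes.}
Fix $0\le\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and set $\rho=\chi(p/R)f^2$. We use \eqref{r2}, \eqref{r3}, the inequality $\|\rho\|_{L^\infty_p}\le\|\pa_p\rho\|_{L^1_p}$ and $R^{-1}\le\mu$ to obtain
\[
[\rho]_I\lesssim\mu^2\mu_+e_I(w)+\mu^2e_I(w)^{\frac12}\|\Box w\|_{L^1(I;L^2)}\lesssim d_I .
\]
Lemma \ref{ghost} with $\varphi_\omega=x\cdot\omega$ gives
\begin{equation}\label{planes}
\int_I\int_{A_R}\int_{\Sp}f(t,\omega,x\cdot\omega)^2\,|\bar\pa_\omega v|^2\,d\omega\,dx\,dt\lesssim d_I\tilde e_I .
\end{equation}
Let
\[
\theta=L^{\eta/2}\max\{\nu/L,\,L^{-1/2}\}.
\]
If $\theta\ge\frac12$, then $\nu^2L^{2\eta-2}\gtrsim1$, and \eqref{box} follows from \eqref{r1}, \eqref{good} and \eqref{planes}. So assume $\theta<\frac12$. Then $j\ge1$, and $r:=|x|\sim R$ on $A_R$.

\emph{Step 2: directions far from radial.}
Fix $t\in I$ and $x\in A_R$, and let $z=\omega\cdot x/r$. Choose $0\le\zeta(z)\le1$ that vanishes for $1-z^2\le\theta^2$, equals $1$ for $1-z^2\ge2\theta^2$, and has $|\zeta^{(i)}|\lesssim\theta^{-2i}$. Let $V$ be the part of the integral \eqref{r1} cut off by $\zeta$.

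Let $F_n(z,p)$ be the integral of $\xi_\omega\pa_p^{-n}f$ over the azimuthal angle on the circle $\omega\cdot x/r=z$. This is a polynomial in $z$ of degree $\lesssim\nu$. By \eqref{r3} and the Sobolev inequalities in $\omega$ and $p$,
\[
|F_n(z,p)|\lesssim\nu\mu^{\frac32-n}e_I(w)^{\frac12}\qquad(|p|\le R).
\]
Apply Bernstein's inequality for trigonometric polynomials in the variable $\arccos z$. It shows that each $z$-derivative of $\zeta F_n$ costs at most a factor $C(\nu/\theta+\theta^{-2})\lesssim L^{1-\eta/2}$. Integrating by parts $n$ times,
\[
V=\int_{-1}^1\zeta(z)(\pa_p^nF_n)(z,rz)\,dz=(-r)^{-n}\int_{-1}^1\big(\pa_z^n(\zeta F_n)\big)(z,rz)\,dz .
\]
Since $\nu\le L$, taking $n$ large gives $|V|^2\lesssim L^{-3}\mu^3e_I(w)$. The contribution of $V$ to \eqref{box} is therefore $\lesssim L^{-3}\mu^3e_I(w)\,R\,e_I(v)\le L^{-2}d_I\tilde e_I$.

By \eqref{good}, the rest of $G[w,v]$ is $\lesssim G_++G_-$, where
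\[
G_\pm=\int_{C_\pm}|f(t,\omega,x\cdot\omega)|\,|\bar\pa_\omega v|\,d\omega,\qquad C_\pm=\{\omega:\pm z\ge1-2\theta^2\}.
\]

\emph{Step 3: the case $L\le\nu^2$.}
The caps $C_\pm$ have area $O(\theta^2)$. By Cauchy--Schwarz and \eqref{planes},
\[
\int_I\int_{A_R}G_\pm^2\lesssim\theta^2d_I\tilde e_I=\nu^2L^{\eta-2}d_I\tilde e_I .
\]

\emph{Step 4: the case $L>\nu^2$.}
Here we use the flux through cones. Let $\varphi=\pm r$ and $D=2R\theta^2$. For $\omega\in C_\pm$ we have
\[
|x\cdot\omega-\varphi|\le D,\qquad|\bar\pa_\omega v|\le|\bar\pa_{\nabla\varphi}v|+C\theta|\pa v|.
\]
Put $F(t,p)=\int\rho\,d\omega$ and $\tilde\rho=F*_p\chi(\cdot/D)$. Then $[\tilde\rho]_I\lesssim Dd_I$ and $\tilde\rho\lesssim d_I$. For $|p|\le R$ we have $|f|\lesssim\nu F^{1/2}$. The image of $d\omega$ under $\omega\mapsto x\cdot\omega$ is $2\pi r^{-1}dp$, so
\[
\int_{C_\pm}|f(t,\omega,x\cdot\omega)|\,d\omega\lesssim\frac\nu R\int_{|p-\varphi|\le D}F^{\frac12}\,dp\lesssim\frac{\nu D^{1/2}}R\,\tilde\rho(t,\varphi)^{\frac12}.
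\]
Lemma \ref{ghost}, with $\tilde\rho$ and $\varphi_\omega=\varphi$, now gives
\[
\int_I\int_{A_R}G_\pm^2\lesssim\frac{\nu^2D}{R^2}\,(D+\theta^2R)\,d_I\tilde e_I\sim\nu^2\theta^4d_I\tilde e_I=\nu^2L^{2\eta-2}d_I\tilde e_I .
\]
This proves \eqref{box}.
\end{proof}

\section{Dyadic formulation of the bootstrap argument}

Let
\[
k=\frac{s-s_1}\sigma=\frac5{4\sigma-2}+\frac\delta\sigma .
\]
We shall use the inequalities
\begin{equation}\label{exps}
k\ge1,\qquad k(\sigma-\tfrac12)>\tfrac54,\qquad s>2+\tfrac k2,\qquad s_1>\tfrac34 .
\end{equation}
At frequency $\lambda$ we propagate angular regularity only above angular frequency $\lambda_+^k$. Let $\nu_\lambda$ be the least dyadic integer that is $\ge\lambda_+^k$. From now on $(\lambda,\nu)$ ranges over pairs with $\nu\ge\nu_\lambda$.

Let $u$ solve \eqref{eq} on $[0,T]$. Define
\begin{alignat*}{3}
u_{\lambda,\nu}&=P_\lambda R_\nu u,&\qquad y_{\lambda,\nu}&=\cE(u_{\lambda,\nu})&\qquad&\text{if }\nu>\nu_\lambda,\\
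u_{\lambda,\nu}&=P_\lambda R_{\le\nu}u,&y_{\lambda,\nu}&=\cE(P_\lambda u)&&\text{if }\nu=\nu_\lambda .
\end{alignat*}
Let $M_{\lambda,\nu}=\lambda^{s_0}\lambda_+^{s_1-s_0}\nu^\sigma$. Then $M_{\lambda,\nu_\lambda}\sim\lambda^{s_0}\lambda_+^{s-s_0}$, and so
\[
\|\pa u(t)\|_X^2\sim\sum M_{\lambda,\nu}^2\|\pa u_{\lambda,\nu}(t)\|_{L^2}^2 .
\]
The bootstrap quantities are
\[
\cA^2=\sum M_{\lambda,\nu}^2\|u_{\lambda,\nu}\|_{W_\lambda}^2,\qquad\cB^2=\sum c_{\lambda,\nu}^2,\quad\text{where }c_{\lambda,\nu}=M_{\lambda,\nu}y_{\lambda,\nu}.
\]

\begin{theorem}\label{apriori}
If $u$ is a Schwartz solution on $[0,T]$ and $\|\pa u[0]\|_X$ is sufficiently small, then $\cA+\cB\lesssim\|\pa u[0]\|_X$.
\end{theorem}

For a Schwartz solution, $\cA$ and $\cB$ are finite and continuous in $T$. At $T=0$ they are $\lesssim\|\pa u[0]\|_X$. By continuity, it suffices to prove the theorem under the assumption
\begin{equation}\label{BA}
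\cA+\cB\le\ve_2,
\end{equation}
where $\ve_2$ is a small constant. We assume \eqref{BA} from now on.

Our sums converge because
\begin{equation}\label{sum}
\sum_{\mu,\nu}\frac{\nu^{1/k}\beta(\mu,\nu)}{M_{\mu,\nu}}<\infty .
\end{equation}
Indeed, the exponent $\frac1k+\frac12+\eta-\sigma$ of $\nu$ is negative. Summing over $\nu\ge\nu_\mu$ leaves $\mu^{\frac12-s_0}$ for $\mu\le1$ and $\mu^{2+\frac k2+k\eta-s}$ for $\mu\ge1$. Note also that $\mu_+\le\nu^{1/k}$ for every pair $(\mu,\nu)$.

To handle averages over rigid motions, let $\|v\|_Y$ be the infimum of $\|\mathsf m\|\,\cE(v_0)$ over all representations $v=\int v_0^\Gamma\,d\mathsf m(\Gamma)$ with $\mathsf m$ a finite signed measure. Then $\|v\|_Y\le\cE(v)$. Integrating rigid motions of $v$ against a measure multiplies $\|v\|_Y$ by at most the mass of that measure. By Lemma \ref{avg}, $R_\nu$ and $R_{\le\nu}$ are therefore bounded for $\|\cdot\|_Y$ and $\|\cdot\|_{W_\lambda}$. At frequency $\lambda$, a gradient costs a factor $\lambda$ in both.

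\begin{lemma}\label{cons}
Condition \eqref{H} holds. Proposition \ref{null} holds with $\|v\|_Y$ in place of $\cE_*(v)$, and
\begin{gather}
\|v\|_{LE}\lesssim\|v\|_Y,\qquad\|G[u,v]+G[\nabla u,v]\|_{L^1L^2}\lesssim\cA\|v\|_Y,\label{c1}\\
\|u_{\lambda,\nu}\|_{W_\lambda}+\|u_{\lambda,\nu}\|_Y\lesssim y_{\lambda,\nu}.\label{c2}
\end{gather}
In particular $\cA\lesssim\cB$.
\end{lemma}

\begin{proof}
By \eqref{point} and Bernstein's inequality,
\begin{align*}
\la x\ra^{\frac12+\eta}|\pa u_{\mu,\nu}|&\lesssim\mu^{1-\eta}\nu^{\frac12+\eta}\|u_{\mu,\nu}\|_{W_\mu},\\
\|\Box u_{\mu,\nu}\|_{L^1L^\infty}&\lesssim\mu^{\frac32}\mu_+\|u_{\mu,\nu}\|_{W_\mu}.
\end{align*}
Both coefficients are at most $\nu^{1/k}\beta(\mu,\nu)$. By \eqref{sum}, the left side of \eqref{H} is $O(\cA)$.

Next apply \eqref{n1} with $w=u_{\mu,\nu}$ and $w=\nabla u_{\mu,\nu}$, and sum using \eqref{sum}. This gives
\[
\|G[u,v^\Gamma]+G[\nabla u,v^\Gamma]\|_{L^1L^2}\lesssim\cA\,\cE_*(v).
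\]
Taking $\Gamma$ to be the identity and absorbing, we get $\cE_*(v)\lesssim\cE(v)$. Minkowski's inequality now extends Proposition \ref{null} to $\|v\|_Y$ and gives \eqref{c1}.

If $v$ has frequency $\sim\lambda$, then
\[
\|\Box v\|_{L^1L^2}\lesssim\cE(v)+\|G[u,\nabla v]\|_{L^1L^2}\lesssim\lambda_+\cE(v).
\]
Thus $\|v\|_{W_\lambda}\lesssim\cE(v)$. Take $v=u_{\lambda,\nu}$ if $\nu>\nu_\lambda$. If $\nu=\nu_\lambda$, take $v=P_\lambda u$ and apply $R_{\le\nu}$. This proves \eqref{c2}.
\end{proof}

For two pieces we abbreviate $u_{(i)}=u_{\mu_i,\nu_i}$, and likewise $y_i$, $c_i$, $M_i$ and $\beta_i=\beta(\mu_i,\nu_i)$. By Lemma \ref{cons} and \eqref{sum},
\begin{equation}\label{basic}
\|G[u_{(1)},v]\|_{L^1L^2}\lesssim\beta_1y_1\|v\|_Y,\qquad\sum_{\mu_1,\nu_1}\nu_1^{1/k}\beta_1y_1\lesssim\cB .
\end{equation}
The first bound also holds for rotations of $u_{(1)}$, and it holds for $\nabla u_{(1)}$ with an extra factor $\mu_1$. It is not good enough when the piece of lower frequency has the higher angular frequency. In that case we let the two factors exchange roles.

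\begin{lemma}\label{swap}
If $\mu_1\le\mu_2$ and $\nu_1\gg\nu_2$, then
\[
\|G[u_{(1)},u_{(2)}]\|_{L^1L^2}\lesssim\mu_1^{\frac12-\eta}(\mu_1)_+^{\frac14}(\mu_2)_+^{\frac14}\,\nu_2^{\frac12+C\eta}\,y_1y_2,
\]
with $C$ an absolute constant. Replacing $u_{(i)}$ by $\nabla u_{(i)}$ costs a factor $\mu_i$.
\end{lemma}

\begin{proof}
Since $\nu_1\gg\nu_{\mu_1}$, the function $g=\pa u_{(1)}$ contains only degrees $\sim\nu_1$. Let $R'=\nu_1/\mu_1\ge1$ and $R=\nu_1^{-\eta}R'$. Let $\Omega$ denote the rotation vector fields. For $r\le R$ and every even $n$,
\[
\|g(r\,\cdot)\|_{L^\infty(\Sp)}\lesssim\nu_1^{1-n}\|\Omega^ng(r\,\cdot)\|_{L^\infty(\Sp)}\lesssim\nu_1^{1-n}(\mu_1R)^n\mu_1^{\frac32}\|\la x/R'\ra^{-1}g\|_{L^2}.
\]
The right side carries the factor $\nu_1^{1-n\eta}$. Take $n$ large and use the $LE$ norms of both pieces at scale $R'$. The region $|x|\le R$ then contributes $O(\mu_1^{1/2}\nu_1^{-1}y_1y_2)$.

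On $|x|\ge R$ apply \eqref{n2} with $w=u_{(2)}$ and $v=u_{(1)}$. Since $\mu_1\le\mu_2\le\nu_2$, the two regions together give
\[
\|G[u_{(1)},u_{(2)}]\|_{L^1L^2}\lesssim\mu_1^{\frac12-\eta}(\mu_2)_+^{\frac12}\nu_2^{1+\eta}\nu_1^{-\frac12+2\eta}y_1y_2 .
\]
By \eqref{basic} the same norm is $\lesssim\mu_1^{1/2}(\mu_1)_+^{1/2}\nu_1^{1/2+\eta}y_1y_2$. Take the geometric mean of these two bounds, with weight $(\frac12+\eta)/(1-\eta)$ on the former. The powers of $\nu_1$ cancel, and the lemma follows. The same proof applies to gradients.
\end{proof}

\section{Proof of the global existence theorem}

\subsection{The source terms}
Fix $(\lambda,\nu)$. Let $P=P_\lambda R_\nu$ if $\nu>\nu_\lambda$, and $P=P_\lambda$ if $\nu=\nu_\lambda$. Thus $y_{\lambda,\nu}=\cE(Pu)$, and
\[
N_{\lambda,\nu}:=\Box_uPu=P\cH(u,u)-\cH(Pu,u)+P\cQ(u,u).
\]

\begin{proposition}\label{source}
We have $\sum M_{\lambda,\nu}^2\|N_{\lambda,\nu}\|_{L^1L^2}^2\lesssim\cB^4$.
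\end{proposition}

\begin{proof}
Call a piece $u_{(1)}$ \emph{low} if $\mu_1\ll\lambda$ and, in the case $\nu>\nu_\lambda$, also $\nu_1\ll\nu$. Since $\nu\ge\lambda^k$,
\begin{equation}\label{notlow}
\lambda\lesssim\nu_1^{1/k}\qquad\text{if $u_{(1)}$ is not low.}
\end{equation}
Write $\cH_1=\cH(\cdot,u_{(1)})$ and split
\[
N_{\lambda,\nu}=\sum_{\rm low}[P,\cH_1]u-\sum_{\rm not\ low}\cH_1Pu+\Big(\sum_{\rm not\ low}P\cH_1u+P\cQ(u,u)\Big).
\]

\textbf{(A) The commutators.}
Let $u_{(1)}$ be low. If $\nu>\nu_\lambda$, only the pieces $f=u_{(2)}$ of $u$ with $\mu_2\sim\lambda$ and $\nu_2\sim\nu$ contribute to $[P,\cH_1]u$. If $\nu=\nu_\lambda$, only the functions $f=P_{\mu_2}u$ with $\mu_2\sim\lambda$ contribute, and we put $\nu_2=\nu_{\mu_2}\sim\nu$. In both cases $\|f\|_Y\lesssim y_2$.

With $K$ the kernel of $P_\lambda$,
\[
[P_\lambda,\cH_1]f=-\int_0^1\!\!\int K(z)\,\cH\big(f(\cdot-z),\,z\cdot\nabla u_{(1)}(\cdot-\vartheta z)\big)\,dz\,d\vartheta .
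\]
In the $L^1L^2$ norm we can move both translations onto $f$. Since $\int|z||K|\lesssim\lambda^{-1}$, \eqref{basic} bounds this commutator by $\mu_1\beta_1y_1y_2$. The same holds with $R_\nu f$ in place of $f$.

For a rotation $O$ we have $\cH(f,g)^O=\cH_O(f^O,g^O)$. Here $\cH_O$ satisfies the null condition, and its coefficients differ from those of $\cH$ by $O(|O-I|)$. With $K$ now the kernel of $R_\nu$ from Lemma \ref{avg},
\[
[R_\nu,\cH_1]f=\int K(O)\big\{(\cH_O-\cH)(f^O,u_{(1)}^O)+\cH(f^O,u_{(1)}^O-u_{(1)})\big\}\,dO .
\]
By Lemma \ref{avg} and \eqref{basic}, its norm is $\lesssim\lambda\nu_1\nu^{-1}\beta_1y_1y_2$. Since $k\ge1$, $\nu_1\le\nu$ and $\lambda\le\nu^{1/k}$, we have $\lambda\nu_1/\nu\le\nu_1^{1/k}$.

Finally, $[P_\lambda R_\nu,\cH_1]=P_\lambda[R_\nu,\cH_1]+[P_\lambda,\cH_1]R_\nu$. Summing over $u_{(1)}$ by \eqref{basic}, we find that the commutators contribute
\[
\lesssim\cB\sum_{\mu_2\sim\lambda,\ \nu_2\sim\nu}c_2
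\]
to $M_{\lambda,\nu}\|N_{\lambda,\nu}\|_{L^1L^2}$. This has $\ell^2$ norm $O(\cB^2)$.

\textbf{(B) The second sum.}
By \eqref{basic} and \eqref{notlow} its norm is $\lesssim\sum_{\rm not\ low}\lambda\beta_1y_1y_{\lambda,\nu}\lesssim\cB y_{\lambda,\nu}$.

\textbf{(C) The remaining products.}
Decompose both factors, and relabel each pair so that $\mu_1\le\mu_2$. Each term is bounded by the $L^1L^2$ norm of one of
\[
G[u_{(1)},u_{(2)}],\qquad G[\nabla u_{(1)},u_{(2)}],\qquad G[u_{(1)},\nabla u_{(2)}].
\]
The third occurs only when $u_{(1)}$ is not low. A term vanishes unless
\[
\lambda\lesssim\mu_2\lesssim\max(\lambda,\mu_1),\qquad\nu\lesssim\max(\nu_1,\nu_2).
\]
When $\nu=\nu_\lambda$, the last condition follows from $\lambda\lesssim\mu_2$. Since $s_1>s_0$,
\begin{equation}\label{ratio}
M_{\lambda,\nu}\lesssim(\lambda/\mu_2)^{s_0}(\nu/\nu_2)^\sigma M_2 .
\end{equation}

Suppose first that $\nu_1\lesssim\nu_2$. The cost of the gradient is $\lesssim\nu_1^{1/k}$ in every case, by \eqref{notlow} and $\mu_1\le\nu_1^{1/k}$. By \eqref{basic} and \eqref{ratio}, these terms contribute
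\[
\lesssim\cB\sum_{\mu_2\gtrsim\lambda,\ \nu_2\gtrsim\nu}(\lambda/\mu_2)^{s_0}(\nu/\nu_2)^\sigma c_2 .
\]
By Young's inequality this has $\ell^2$ norm $O(\cB^2)$.

Suppose now that $\nu_1\gg\nu_2$. The gradient costs at most $(\mu_2)_+$. By Lemma \ref{swap} and \eqref{ratio}, each term contributes
\[
\lesssim\Big(\frac\lambda{\mu_2}\Big)^{s_0}\Big(\frac\nu{\nu_1}\Big)^\sigma\Big[\mu_1^{\frac12-\eta-s_0}(\mu_1)_+^{\frac14+s_0-s_1}\Big]\Big[(\mu_2)_+^{\frac54}\nu_2^{\frac12-\sigma+C\eta}\Big]c_1c_2 .
\]
Since $s_0<\frac12$ and $s_1>\frac34$, the first bracket is at most $\min(\mu_1,\mu_1^{-1})^\eta$. Since $(\mu_2)_+\le\nu_2^{1/k}$ and $k(\sigma-\frac12)>\frac54$, the second is at most $\nu_2^{-\eta}$. The sum of these terms is thus bounded by the product
\[
\Big(\sum_{\mu_2\gtrsim\lambda}\Big(\frac\lambda{\mu_2}\Big)^{s_0}\sum_{\nu_2}\nu_2^{-\eta}c_2\Big)\Big(\sum_{\nu_1\gtrsim\nu}\Big(\frac\nu{\nu_1}\Big)^\sigma\sum_{\mu_1}\min(\mu_1,\mu_1^{-1})^\eta c_1\Big).
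\]
The first factor depends only on $\lambda$ and the second only on $\nu$. Each has $\ell^2$ norm $O(\cB)$, by Cauchy--Schwarz and Young's inequality.
\end{proof}

Proposition \ref{source} gives $\cB\lesssim\|\pa u[0]\|_X+\cB^2$. Together with $\cA\lesssim\cB$ and \eqref{BA}, this proves Theorem \ref{apriori}.

\subsection{Proof of Theorem \ref{main}}
First let the data be Schwartz. The local solution stays Schwartz, by the usual weighted energy estimates. Theorem \ref{apriori} gives \eqref{unif} on its interval of existence. The $X$ norm controls the $W^{1,\infty}$ norm, so the solution is global.

Let $\tilde u$ be a second such solution, and let $v=u-\tilde u$. Then
\[
\Box_uv=\cH(\tilde u,v)+\cQ(u,v)+\cQ(v,\tilde u).
\]
The proof of the second estimate in \eqref{c1} applies equally with $w$ a piece of $\tilde u$. Hence $\cE(v)\lesssim\|\pa v(0)\|_{L^2}+\ve\cE(v)$, which gives \eqref{lip}. Taking $\tilde u=0$ bounds $\cE(u)$ by $C\|\pa u[0]\|_{L^2}$. Then \eqref{c1} gives $\|\Box u\|_{L^1L^2}\lesssim\|\pa u[0]\|_{L^2}$, uniformly in $T$.

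General data can be approximated in $H^s\cap X$ by Schwartz data: truncate in frequency and degree, and then smooth the Fourier transform radially. The gradients of the corresponding solutions are bounded in $L^\infty(H^s\cap X)$, and they are Cauchy in $L^\infty L^2$ by \eqref{lip}. Their limit is the gradient of a global solution satisfying \eqref{unif} and \eqref{lip}. Uniqueness and continuity in $H^s$ follow from the local theory. Finally $\Box u\in L^1([0,\infty);L^2)$, which implies scattering in the energy norm. \qed

\section{Sharpness of the threshold}

\subsection{The background waves}
Put $\tau=t+x_1$, $\vs=t-x_1$ and $x'=(x_2,x_3)$, so that $\Box=4\pa_\tau\pa_\vs-\Delta'$. Let $F(\tau)=\int\hat F(\ell)e^{i\ell\tau}d\ell$ with $\hat F$ supported in $[\frac12,2]$, and let $b$ be a Schwartz function on $\R^2$. Then
\begin{equation}\label{phi}
\phi=\iint\hat F(\ell)\,b(\zeta)\,e^{i(\ell\tau+\sqrt\ell\,\zeta\cdot x'+|\zeta|^2\vs/4)}\,d\zeta\,d\ell
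\end{equation}
is a free wave. It is a superposition of the focus wave modes of \cite{Br}, and we use it to concentrate a wave along the null line $\vs=0$, $x'=0$.

\begin{lemma}\label{back}
For each $s$ there is $n$ such that, for $0\le\sigma\le1$,
\[
\|\la x\ra^\sigma\pa\phi(0)\|_{H^s}\lesssim\|\la\tau\ra^\sigma F\|_{L^2}\,\|\la\zeta\ra^nb\|_{H^1}.
\]
\end{lemma}

\begin{proof}
The spatial frequency in \eqref{phi} is $\xi=(\ell-|\zeta|^2/4,\sqrt\ell\,\zeta)$. We have $|\xi|=\ell+|\zeta|^2/4$ and $d\xi=|\xi|\,d\ell\,d\zeta$. Hence
\[
\hat\phi(0,\xi)=c|\xi|^{-1}\hat F(\ell)b(\zeta),\qquad\ell=\tfrac12(|\xi|+\xi_1),\quad\zeta=\xi'/\sqrt\ell,
\]
and $\widehat{\pa_t\phi}=i|\xi|\hat\phi$. For $\ell\sim1$ we have $|\xi|\sim\la\zeta\ra^2$ and $|\nabla_\xi(\ell,\zeta)|\lesssim\la\zeta\ra$. This proves the cases $\sigma=0$ and $\sigma=1$. The others follow by interpolation in $F$, after inserting a fixed cutoff in $\ell$.
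\end{proof}

Both counterexamples use the Hermitian matrix
\[
\Phi=\begin{pmatrix}0&\phi\\\bar\phi&0\end{pmatrix}
\]
as a coefficient in an equation for $v=(v_+,v_-)\in\mathbb C^2$. In real variables this gives systems of the form \eqref{eq}, symmetry included. The entries of $\Phi$ oscillate but its eigenvalues $\pm|\phi|$ do not, and so their effect on a high frequency wave accumulates along the ray.

\subsection{Proof of Theorem \ref{blowup}}
Extend $Q_0$ complex bilinearly, and consider the system for $(\phi,v,w)\in\mathbb C\times\mathbb C^2\times\mathbb C$,
\begin{equation}\label{sys}
\Box\phi=0,\qquad\Box v=Q_0(\Phi,\pa_2v)+Q_0(\Phi,v),\qquad\Box w=Q_0(w,w)+Q_0(v_+,w).
\end{equation}
We may assume that $s$ is an integer. Fix $\eta>0$ with $\sigma-\frac12+5\eta<-\frac1p$, and fix $B>\sqrt8\,(2s+10)$. Put
\[
T=\ve^{-p},\qquad A=\frac{B\log T}T,\qquad W=T^\eta .
\]
Constants may depend on $s,\eta,B$. We write $O(T^{-\infty})$ for a quantity that is $O(T^{-n})$ for every $n$. Fix $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-10,10]$.

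\emph{Step 1: the background.}
Let $F$ be obtained from $-iAe^{i\tau}\chi(\tau/T)$ by a fixed smooth Fourier cutoff to $[\frac12,2]$ that equals $1$ near $1$. The cutoff changes the function and its derivatives by $O(T^{-\infty})$. Let $b(\zeta)=W^4b_0(W^2\zeta)$, where $b_0$ is Schwartz, has integral $1$, and has all other moments zero.

Then $|\pa\phi|+|\pa^2\phi|\lesssim A$ everywhere. Taylor expansion in $\zeta$ in \eqref{phi} gives
\begin{equation}\label{flat}
\pa\phi=\pa(-iAe^{i\tau})+O(T^{-\infty})\qquad\text{for }|\tau|\le10T,\quad|(\vs,x')|\le2W .
\end{equation}
By Lemma \ref{back},
\[
\|\la x\ra^\sigma\pa\phi(0)\|_{H^s}\lesssim AT^{\frac12+\sigma}W^4\lesssim T^{\sigma-\frac12+5\eta}=o(\ve).
\]

\emph{Step 2: a growing solution.}
With $\phi$ replaced by $-iAe^{i\tau}$, the equation for $v$ becomes
\begin{equation}\label{model}
(4\pa_\tau\pa_\vs-\Delta')v=2A\begin{pmatrix}0&e^{i\tau}\\e^{-i\tau}&0\end{pmatrix}\pa_\vs(\pa_2+1)v .
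\end{equation}
For $\lambda>0$ and $\xi'=(\xi_2,\xi_3)$ with $|\xi_2-A^{-1}|\le1$, it has the exact solutions
\[
V_{\lambda,\xi'}=e^{i(\lambda\vs+\xi'\cdot x'+|\xi'|^2\tau/(4\lambda))+\kappa\tau}\Big(e^{i\tau/2},\ \frac{2\kappa+i}{A(1+i\xi_2)}\,e^{-i\tau/2}\Big),
\]
where
\[
\kappa=\frac i2\sqrt{1+A^2(\xi_2-i)^2}.
\]
We have $\operatorname{Re}\kappa=A/\sqrt8+O(A^2)$ and $\pa_{\xi_2}^j\kappa=O(A^j)$. Let
\[
V=\iint\psi(\lambda-T^2,\,\xi_2-A^{-1},\,\xi_3)\,V_{\lambda,\xi'}\,d\lambda\,d\xi',
\]
with $\psi\not\equiv0$ smooth and supported in the unit ball.

For $|\tau|\le10T$, each derivative in $(\lambda,\xi')$ of $e^{i|\xi'|^2\tau/(4\lambda)+\kappa\tau}$ costs a factor $O(\log T)$. Integration by parts therefore gives, for all $\alpha$ and $n$,
\begin{equation}\label{Vb}
|\pa^\alpha V|\lesssim T^{2|\alpha|}e^{A\tau/\sqrt8}\big\la(\vs,x')/\log T\big\ra^{-n}.
\end{equation}
Let $\tilde V$ be $V$ multiplied by a smooth cutoff at scale $W$, equal to $1$ for $|(\vs,x')|\le W$ and supported in $|(\vs,x')|\le2W$. By \eqref{flat} and \eqref{Vb}, $\tilde V$ solves the second equation of \eqref{sys} on $[0,T]$ up to an error $O(T^{-\infty})$ in $L^\infty L^2$.

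Let $v$ be the exact solution of this linear equation with the data of $T^{-2s-4}\tilde V$. By \eqref{Vb}, $\|\la x\ra^\sigma\pa v(0)\|_{H^s}\lesssim T^{-1}$. The energy inequality loses at most a factor $e^{CAT}=T^{CB}$. Hence
\[
\|\pa(v-T^{-2s-4}\tilde V)\|_{L^\infty L^2}=O(T^{-\infty}).
\]

Put $K=T^{B/\sqrt8}$. For $\tau\in[T,T+1]$, Plancherel's theorem in $(\vs,x')$ and \eqref{Vb} give $\|\pa_t\tilde V_+\|_{L^2_{\vs,x'}}\gtrsim T^2K$. Define
\[
\Theta=K^{-1}\chi_1(\tau-T)\,\overline{\pa_t\tilde V_+},
\]
where $0\le\chi_1\in C_c^\infty(0,1)$ is not identically zero. Then $\Theta$ is supported in $\{0<t<T,\ |x|<T\}$, and
\begin{equation}\label{test}
\Big|\iint\pa_tv_+\,\Theta\,dx\,dt\Big|\gtrsim T^{-2s}K,\qquad\|\Box\Theta\|_{L^1_{t,x}}\lesssim T^7 .
\end{equation}

\emph{Step 3: blow-up.}
For complex $z,z'$ with $|z|,|z'|\le1$, prescribe for \eqref{sys} the data of $\phi$ and of $zv$, together with
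\[
w(0)=0,\qquad\pa_tw(0)=-z'T^{-3}\chi(|x|/T).
\]
The data of $w$ have weighted norm $O(T^{-1})$. So all these data have norm at most $\ve$ when $\ve$ is small.

Suppose that each of them has a smooth solution on $[0,T]\times\R^3$. By uniqueness for linear equations, its first two components are $\phi$ and $zv$. As in Nirenberg's example (see \cite{Kl80}), $e^{-w}$ solves a linear equation, namely $\Box\Psi=zQ_0(v_+,\Psi)$. Therefore
\[
e^{-w}=1+z'\Psi_z,
\]
where $\Psi_z$ is the solution of this linear equation with data $(0,T^{-3}\chi(|x|/T))$. The left side never vanishes, for any $|z'|\le1$. It follows that $|\Psi_z|<1$ on $[0,T]\times\R^3$ for all $|z|\le1$.

The function $\Psi_z(t,x)$ is holomorphic in $z$. By Cauchy's estimate, $\dot\Psi=\pa_z\Psi_z|_{z=0}$ satisfies $|\dot\Psi|\le1$. Near the support of $\Theta$ we have $\Psi_0=T^{-3}t$, and so
\[
\Box\dot\Psi=Q_0(v_+,\Psi_0)=T^{-3}\pa_tv_+
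\]
there. Testing against $\Theta$ and using \eqref{test} gives $K\lesssim T^{2s+10}$. For large $T$ this contradicts the choice of $B$. \qed

\subsection{Proof of Theorem \ref{endpoint}}
Consider the system
\[
\Box\phi=0,\qquad\Box v=Q_0(\Phi,\pa_1v).
\]

\emph{Step 1: the background.}
Let $A_0(\tau)=(\la\tau\ra\log(2+\tau^2))^{-1}$. Let $A$ be the convolution of $A_0$ with a nonzero, nonnegative Schwartz function whose Fourier transform is supported in $[-\frac12,\frac12]$. Then $A\sim A_0$, and $|A^{(j)}|\lesssim A/\la\tau\ra$ for $j\ge1$. In \eqref{phi} take
\[
F=\ve'e^{i\tau}A(\tau),\qquad b(\zeta)=(4\pi)^{-1}e^{-|\zeta|^2/4}.
\]
Since $\la\tau\ra^{1/2}A\in L^2$, Lemma \ref{back} gives $\|\la x\ra^{1/2}\pa\phi(0)\|_{H^s}\le\ve/2$ for small $\ve'$. The equation for $v$ is then a linear hyperbolic system, and its solutions are global.

The wave $\phi$ is radial in $x'$, and $\phi=F(\tau)/(1-i\vs)$ on $x'=0$. The function $f=|F'|$ satisfies
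\[
f\sim\ve'A,\qquad|f'|+f^2\in L^1(\R),\qquad\int_0^\infty f=\infty .
\]

\emph{Step 2: a ray with unbounded frequency.}
The principal symbol of the equation for $v$ is $Q_0(\xi,\xi)-\xi_1Q_0(\pa\Phi,\xi)$. Its eigenvalues are
\[
p_\pm=Q_0(\xi,\xi)\pm\xi_1|Q_0(\pa\phi,\xi)|.
\]
By symmetry, the Hamiltonian flow of $p_+$ preserves the set $x'=\xi'=0$. On this set write $\xi=\xi_1(-c,1,0,0)$, with $\xi_1>0$ and $c$ near $1$. The equation $p_+=0$ becomes
\[
1-c=\Big|\pa_\tau\phi-\frac{1-c}{1+c}\,\pa_\vs\phi\Big|.
\]
Here $|\pa_\tau\phi|=f/\la\vs\ra$, and $\pa_\vs\phi/\pa_\tau\phi$ is bounded together with its derivatives. By the implicit function theorem, $c=c(t,x_1)$ satisfies $c<1$ and
\begin{equation}\label{speed}
1-c=f(\tau)\la\vs\ra^{-1}+O(f^2),
\end{equation}
and this expansion may be differentiated once. At these points $p_-\ne p_+$.

Follow the bicharacteristic $\dot x_1=c$, $\dot\xi_1=-\xi_1\pa_1c$, with $x_1(0)=0$ and $\xi_1(0)=1$. Along it $\dot\tau\sim1$ and $\dot\vs=1-c>0$. Since $f$ is not integrable, \eqref{speed} forces $\vs\to\infty$. Since $\pa_1=\pa_\tau-\pa_\vs$,
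\[
\frac d{dt}\log\xi_1=\frac{f\vs}{\la\vs\ra^3}+O(|f'|+f^2)=\frac d{dt}\log\la\vs\ra+O(|f'|+f^2).
\]
Hence $\xi_1(t)\sim\la\vs(t)\ra\to\infty$.

\emph{Step 3: a Gaussian beam.}
Fix $t_*>0$, and let $d$ be the distance to the ray at time $t\in[0,t_*]$. Near the bicharacteristic, $p_+$ is a simple eigenvalue with $\pa_{\xi_0}p_+\ne0$. It is analytic in $\xi$, and so is a corresponding eigenvector $\mathbf e$. Ralston's construction \cite{Ra} gives a complex phase $\psi$ such that $\psi$ is real and $\pa\psi=\xi(t)$ on the ray, while
\[
\operatorname{Im}\psi\gtrsim d^2,\qquad p_+(t,x,\pa\psi)=O(d^3).
\]
Let $v^\lambda$ be
\[
e^{i\lambda\psi}\big(\alpha(t)\mathbf e(t,x,\pa\psi)+\lambda^{-1}\alpha_1(t)\big),
\]
cut off to a small neighborhood of the ray. Insert it into the equation, and consider the coefficient of $\lambda$ on the ray. Its component along $\mathbf e$ vanishes if $\alpha$ solves a linear ordinary differential equation, which we solve with $\alpha(0)=1$. Its other component is cancelled by a choice of $\alpha_1$, since $p_-\ne0$.

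The remaining error is $O((\lambda^2d^3+\lambda d+1)e^{-\lambda\operatorname{Im}\psi})$. Its $L^2$ norm is $O(\lambda^{-1/4})$, whereas $\|\pa v^\lambda\|_{L^2}\sim\lambda^{1/4}$. So the exact solution $v$ with the same data agrees with $v^\lambda$ on $[0,t_*]$, up to a relative error $o(1)$ in the energy norm as $\lambda\to\infty$.

Let $E=\int\bT^0_0\,dx$ be the energy of $v$. Since $\Box\Phi=0$, \eqref{div} gives
\[
\dot E=\tfrac12\operatorname{Re}\int\big(Q_0(\pa_t\Phi,v)\cdot\overline{\pa_1v}-Q_0(\pa_1\Phi,v)\cdot\overline{\pa_tv}\big)\,dx .
\]
To leading order $\pa v=i\lambda\xi(t)v^\lambda$, and $v^\lambda$ is concentrated on the ray and parallel to $\mathbf e$. By first order perturbation theory for a simple eigenvalue,
\[
|\dot E|\lesssim\Big(\big|(\pa_t+c\pa_1)|c\,\pa_t\phi+\pa_1\phi|\big|+o(1)\Big)E,
\]
where the right side is evaluated on the ray with $c$ frozen. Now $\pa_t+c\pa_1=(1+c)\pa_\tau+(1-c)\pa_\vs$ and $1-c=O(f)$. Thus $|\dot E|\lesssim(|f'|+f^2+o(1))E$. For large $\lambda$ it follows that $E(t_*)\gtrsim E(0)$, with a constant independent of $t_*$.

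The function $\pa v^\lambda(t)$ concentrates at spatial frequency $\lambda\xi_1(t)(1,0,0)$, and at $t=0$ it concentrates at $x=0$. For large $\lambda$ we therefore have
\[
\|\pa v(t_*)\|_{H^s}\gtrsim(\lambda\xi_1(t_*))^sE(0)^{\frac12},\qquad\|\la x\ra^{\frac12}\pa v(0)\|_{H^s}\lesssim\lambda^sE(0)^{\frac12},
\]
again with constants independent of $t_*$. Multiply $v$ by a constant so that the second norm equals $\ve/2$. Then $\|\pa v(t_*)\|_{H^s}\gtrsim\ve\,\xi_1(t_*)^s$, which exceeds $C_0$ if $t_*$ was chosen large enough. \qed

\end{document}
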